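\documentclass[12pt,reqno,oneside,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\dH}{\dim_{\mathrm H}}
\newcommand{\dB}{\dim_{\mathrm B}}
\newcommand{\dU}{\overline{\dim}_{\mathrm B}}
\newcommand{\dD}{\dim_{\mathrm D}}
\newcommand{\eps}{\varepsilon}

\begin{document}
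\title[Measures of full dimension for toral endomorphisms]{On measures of full dimension for \\ expanding toral endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification.} Primary 37C45 Secondary 28A80 37D35
\\ \indent
{\em Key words and phrases.} toral endomorphism, measure of full dimension, Hausdorff dimension, box dimension, dimension gap}

\begin{abstract}
Kenyon and Peres proved that every compact set invariant under a direct sum of conformal expanding toral endomorphisms carries an ergodic measure of full Hausdorff dimension. We determine all expanding integer matrices for which this conclusion holds. It holds if and only if either every power of the matrix has irreducible characteristic polynomial, or Galois conjugate eigenvalues always have the same modulus. In the first case, the Hausdorff and box dimensions of every compact invariant set agree and are an explicit function of its entropy. For every matrix outside the two cases, we construct a transitive invariant set whose Hausdorff dimension exceeds the supremum of the dimensions of its invariant measures. Such matrices exist in every dimension $d\geq3$.
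\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction and main results}\label{sec:1}

The usual way to bound the Hausdorff dimension of an invariant set from below is to find a large invariant measure on it. The Hausdorff dimension of a Borel probability measure $\mu$ is
\[
\dH\mu=\inf\{\dH F:\, \mu(F)=1\}.
\]
If $T$ is a continuous map and $K$ is a non-empty compact set with $TK\subseteq K$, then we call $K$ an \emph{invariant set}, and its \emph{dynamical dimension} is
\[
\dD K=\sup\{\dH\mu:\, \mu \text{ is a $T$-invariant probability measure on } K\}.
\]
Clearly $\dD K\leq\dH K$. If $\dH\mu=\dH K$, then $\mu$ is said to have \emph{full dimension}. Whether every invariant set of an expanding map carries an ergodic measure of full dimension is a question that goes back to Kenyon and Peres~\cite{KP} and Gatzouras and Peres~\cite{GPsurvey}.

The answer is yes for conformal maps~\cite{GP}. The prototype is Furstenberg's theorem~\cite{Furstenberg} that an invariant set of $x\mapsto bx \bmod 1$ has Hausdorff and box dimension $h_{\mathrm{top}}(K)/\log b$. The answer is also yes for the carpets of Bedford~\cite{Bedford} and McMullen~\cite{McMullen}, although their Hausdorff and box dimensions usually differ. Kenyon and Peres~\cite{KP} extended this to all invariant sets of toral endomorphisms that are direct sums of conformal ones.

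For general expanding maps the answer is no, by an example of Das and Simmons~\cite{DS}. Their construction relies on Lyapunov exponents that vary from one measure to another, which cannot happen for a linear map of the torus. To our knowledge, the question has remained open for linear maps in general.

\subsection*{Main contribution}
We answer the question for every expanding toral endomorphism. The answer is negative in general, and the matrices for which it is positive have a simple algebraic description. Besides a class which is essentially that of~\cite{KP}, there is exactly one more: the totally irreducible matrices. For these we extend Furstenberg's formula to all invariant sets, with no assumption of conformality.

Our starting point is Kolossv\'ary's work~\cite{Kolossvary} on the intermediate dimensions of Bedford--McMullen carpets, which were later determined exactly in~\cite{BK}. There the address of an approximate square is cut into windows that are counted separately, words are sorted into good and bad ones according to a statistic of a window, and lower bounds come from measures that switch from one distribution to another. On a carpet, switching improves the intermediate dimensions but cannot improve the Hausdorff dimension. We show that when the slow directions are irrational, each window contributes a concave, non-linear function of the entropy. Repeated switching then does improve the Hausdorff dimension, even if it is too rare for any invariant measure to detect.

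\subsection*{Expanding toral endomorphisms}
Let $A$ be a $d\times d$ integer matrix which is \emph{expanding}, that is, all its eigenvalues have modulus greater than $1$. Let $Tx=Ax \bmod \Z^d$ be the induced map of $\T^d=\R^d/\Z^d$.

\begin{definition}
The matrix $A$ is \emph{totally irreducible} if the characteristic polynomial of $A^k$ is irreducible over $\mathbb Q$ for every $k\geq1$. It is \emph{balanced} if any two Galois conjugate eigenvalues of $A$ have the same modulus.
\end{definition}

Equivalently, $A$ is totally irreducible if its characteristic polynomial is irreducible and no ratio of two distinct eigenvalues is a root of unity. Direct sums of conformal integer matrices are balanced.

\subsubsection*{Notation}
Let $0<\chi_1<\dots<\chi_J$ be the distinct values of $\log|\lambda|$ for the eigenvalues $\lambda$ of $A$. Let $E_j\subseteq\R^d$ be the sum of the generalised eigenspaces belonging to $\chi_j$, and $d_j=\dim E_j$. We write $\pi_j$ for the projection onto $V_j:=E_1\oplus\dots\oplus E_j$ along the remaining $E_i$. Set
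\[
\Psi_j:=d_1\chi_1+\dots+d_j\chi_j,\qquad \Psi_0:=0,\qquad 1/\chi_{J+1}:=0,
\]
so that $\Psi_J=\log|\det A|$. For $0\leq h\leq\Psi_J$ define
\begin{equation}\label{eq:s}
s_A(h):=\sum_{j=1}^J\Big(\frac1{\chi_j}-\frac1{\chi_{j+1}}\Big)\min\{h,\Psi_j\}.
\end{equation}
This is the Lyapunov dimension that corresponds to entropy $h$. Indeed, summation by parts gives
\begin{equation}\label{eq:s2}
s_A(h)=d_1+\dots+d_{j-1}+\frac{h-\Psi_{j-1}}{\chi_j}\qquad\text{if }\Psi_{j-1}\leq h\leq\Psi_j .
\end{equation}
The function $s_A$ is increasing and concave, and it is linear only if $J=1$.

\subsection*{Results illustrated with an example}
The matrix $B=\left(\begin{smallmatrix}2&1\\1&3\end{smallmatrix}\right)$ has eigenvalues $(5\pm\sqrt5)/2$ and is totally irreducible. We show that every invariant set $K\subseteq\T^2$ of $B$ has Hausdorff and box dimension $s_B(h_{\mathrm{top}}(K))$. Thus $B$ has no analogue of a Bedford--McMullen carpet.

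Now let $A=B\oplus 2I$ act on $\T^2\times\T^2$, and expand points in base $A$. In a first phase allow all digits in the first factor and only the digit $0$ in the second. In a second phase do the opposite. Alternate the two phases, in equal proportion and in runs whose lengths grow slowly to infinity. Every invariant measure on the resulting invariant set lives on $(\T^2\times\{0\})\cup(\{0\}\times\T^2)$, so it has dimension at most $2$. However, the method of Section~\ref{sec:4} shows that the set itself has dimension at least
\[
s_B\big(\tfrac12\log5\big)+1>2.37.
\]
The reason is that the first phase produces more entropy than the slow direction of $B$ can hold, and the surplus fills that direction during the second phase. A variant works for $B\oplus(2)$ on $\T^3$, where it gives a gap of more than $0.18$.

\subsection{Formal statements}

\subsubsection*{Classification}
\begin{theorem}\label{thm:class}
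For an expanding integer matrix $A$, the following are equivalent.
\begin{enumerate}[(i)]
\item Every invariant set carries an ergodic measure of full dimension.
\item $\dD K=\dH K$ for every invariant set $K$.
\item $A$ is totally irreducible or balanced.
\end{enumerate}
\end{theorem}

Condition (iii) always holds if $d\leq2$. If $d=3$, it fails precisely when the characteristic polynomial has an irreducible quadratic factor whose roots have different moduli. Irreducibility alone is not enough, as the companion matrix of $x^4-5x^2+5$ shows. The balanced case is a small extension of~\cite{KP}, which we deduce from~\cite{FengHuang}. The substance of Theorem~\ref{thm:class} lies in the next two results.

\subsubsection*{Totally irreducible matrices}
\begin{theorem}\label{thm:irr}
Let $A$ be expanding and totally irreducible. Then $\dH\mu=s_A(h(\mu))$ for every ergodic measure $\mu$, and every invariant set $K$ satisfies
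\[
\dH K=\dB K=s_A(h_{\mathrm{top}}(K)).
\]
In particular, every ergodic measure of maximal entropy on $K$ has full dimension.
\end{theorem}

In contrast, invariant sets of diagonal matrices need not even have a box dimension~\cite{Jurga}.

The proof follows the strategy of Hochman~\cite{Hochman,HochmanRd}, in which exponential separation turns surplus entropy into saturation along some direction. Jordan and Rapaport~\cite{JR} carried this out for ergodic measures on the line, and the case $d=2$ of Theorem~\ref{thm:irr} can be deduced from their result and the Ledrappier--Young formula~\cite{FengHu}. For real eigenvalues and Bernoulli measures, the closest results are those of Rapaport~\cite{Rapaport}, whose non-conformal partitions we use, and Z.~Feng~\cite{ZFeng}. Integral self-affine sets are also studied in~\cite{Kirat}. The recent paper~\cite{LPZ} concerns self-affine sets under irreducibility assumptions on the linear parts, whereas here the linear parts are powers of one matrix.

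We have to allow arbitrary ergodic measures, any number of exponents, and complex eigenvalues, several of which may share a modulus. We do not use an inverse theorem for entropy. Instead, we extract approximate translation invariance from Pinsker's inequality.

\subsubsection*{Dimension gap}
\begin{theorem}\label{thm:gap}
Let $A$ be expanding and not totally irreducible. Suppose that an eigenvalue $\lambda$ has Galois conjugates of different moduli, and let $\chi<\chi'$ be the two smallest distinct values of $\log|\lambda'|$ among the conjugates $\lambda'$ of $\lambda$. Then for every $\eps>0$ there is a topologically transitive compact set $K$ with $TK=K$ and
\[
\dH K\geq\dD K+\frac14\Big(1-\frac{\chi}{\chi'}\Big)-\eps.
\]
\end{theorem}

\subsubsection*{Structure of paper}
Section~\ref{sec:2} sets up digit expansions and approximate cubes, and gives the general upper and lower bounds. Theorems~\ref{thm:irr}, \ref{thm:gap} and~\ref{thm:class} are proved in Sections~\ref{sec:3}, \ref{sec:4} and~\ref{sec:5}, in this order. Section~\ref{sec:6} contains an application to self-affine sets and some questions.

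\section{Preliminaries}\label{sec:2}

\subsection{Symbolic notation}
Fix a complete set $\cA\subset\Z^d$ of representatives of $\Z^d/A\Z^d$, whose elements we call digits. For a sequence of digits $(a_k)$ put
\[
x=\sum_{k\geq1}A^{-k}a_k,\qquad z_n=\sum_{k=1}^nA^{n-k}a_k .
\]
We call $z_n$ the \emph{value} of the word $a_1^n=a_1\ldots a_n$. The values of the words of length $n$ form a complete set of residues modulo $A^n\Z^d$, and in particular a word is determined by its value.

The map $(a_k)\mapsto x \bmod\Z^d$ is continuous and intertwines the shift with $T$. It is onto, because its image is closed and contains all iterated preimages of each of its points. A \emph{digit process} is a stationary ergodic process $(a_k)_{k\in\Z}$ with values in $\cA$. Since ergodic measures lift through factor maps, every ergodic measure $\mu$ of $T$ is the law of $x\bmod \Z^d$ for some digit process, whose entropy is at least $h(\mu)$.

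The letter $C$ and the notation $O(1)$ stand for constants which may change from line to line. Unless stated otherwise, they depend only on $A$ and $\cA$.

\subsection{Approximate cubes}\label{sec:cubes}
In this subsection $A$ is totally irreducible, hence diagonalisable over $\mathbb C$. Choose an inner product on $\R^d$ in which the $E_j$ are orthogonal and
\[
A=RD=DR,\qquad D|_{E_j}=e^{\chi_j}I,\qquad R \text{ orthogonal}.
\]
Let $V$ be any $D$-invariant subspace. We write $\pi_V$ for the orthogonal projection onto it and $\Psi(V)=\log\det D|_V$. Fix an orthonormal basis of $V$ consisting of eigenvectors of $D$. A \emph{level $n$ cell} of $V$ is a product of dyadic intervals, of length $2^{-\lfloor n\chi_j/\log2\rfloor}$ in each coordinate lying in $E_j$. These partitions are nested, and a level $n$ cell is comparable to the image of a unit cube under $D^{-n}$.

Let $[Y]_n$ denote the level $n$ cell containing $Y$. If $Y$ is a bounded random vector with law $\rho$, then we write
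\[
H_n(\rho):=H([Y]_n),\qquad H_{n,m}(\rho):=H_m(\rho)-H_n(\rho)=H([Y]_m\mid[Y]_n)\quad(n\leq m).
\]
The following standard facts come from concavity of entropy, together with the observation that two partitions have the same entropy up to $O(1)$ if each atom of either meets boundedly many atoms of the other.
\begin{enumerate}[(E1)]
\item $H_{n,m}$ is concave, and $0\leq H_{n,m}\leq(m-n)\Psi(V)+C$.
\item $H_n$ changes by $O(1)$ if we translate $Y$, apply an orthogonal map commuting with $D$, or add a random vector $\xi$ with $|D^n\xi|\leq C$.
\item $H_{n+m}(\rho)=H_m(D^n\rho)+O(1)$.
\item $H_n(\rho*\rho')\geq H_n(\rho)-C$.
\end{enumerate}
By (E2), the choice of basis matters only up to $O(1)$.

Given $t>0$, let $n_j=\lfloor t/\chi_j\rfloor$ and $n_{J+1}=0$. The cells
\begin{equation}\label{eq:cube}
\big([\pi_1x]_{n_1},\dots,[\pi_Jx]_{n_J}\big)
\end{equation}
specify an \emph{approximate cube} around $x$, with all sides comparable to $e^{-t}$. Digits in the $j$th \emph{window} $n_{j+1}<k\leq n_j$ are visible at this scale only through $\pi_j$. The lengths of the windows are the weights in~\eqref{eq:s}.

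\subsection{Covering strategy}
The following standard bound holds for every expanding matrix.

\begin{lemma}\label{lem:cover}
Let $Q$ be bounded and $0\leq h\leq\Psi_J$. Suppose that for all large $n$ the set $F$ is covered by $e^{nh+o(n)}$ translates of $A^{-n}Q$. Then $\dU F\leq s_A(h)\leq h/\chi_1$.
\end{lemma}
\begin{proof}
The set $A^{-n}Q$ lies in a product of balls in the spaces $E_i$, of radii $e^{-n\chi_i+o(n)}$. So for each $j$ it is covered by $\exp\big(n\sum_{i<j}d_i(\chi_j-\chi_i)+o(n)\big)$ balls of radius $e^{-n\chi_j}$. Choose $j$ as in~\eqref{eq:s2}. The second inequality is clear from~\eqref{eq:s}.
\end{proof}

A Bowen ball of order $n$ and small radius lies in a translate of $A^{-n}Q$ for a fixed ball $Q$. Hence $\dU K\leq s_A(h_{\mathrm{top}}(K))$ for every invariant set $K$.

\subsection{General scheme for lower bound}
The next proposition estimates the mass of a ball window by window. It does not require stationarity.

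\begin{prop}\label{prop:blocks}
Let $A$ be totally irreducible and $0\leq h\leq\Psi_J$. Let $l_k\to\infty$ be positive integers such that $t_k=l_1+\dots+l_k$ satisfies $l_{k+1}/t_k\to0$. Let $w_k$ be the values of independent random words of lengths $l_k$. Assume that, for some $\eps_k\to0$,
\begin{equation}\label{eq:slab}
\PP(\pi_jw_k\in Q)\leq\exp\big(-l_k(\min\{h,\Psi_j\}-\eps_k)\big)
\end{equation}
for all $j$, $k$ and all level $0$ cells $Q$ of $V_j$. Then the law of $x=\sum_kA^{-t_k}w_k$ gives mass at most $r^{s_A(h)-o(1)}$ to every ball of radius $r$, uniformly as $r\to0$.
\end{prop}
\begin{proof}
Consider a ball with centre $x_0$ and radius $e^{-t}$. For each $k$ with $t_k\leq t/\chi_1$, let $j(k)$ be the largest $j$ with $t_k\leq t/\chi_j$. If $x$ is in the ball, then $|\pi_{j(k)}A^{t_k}(x-x_0)|\leq1$. Since
\[
A^{t_k}x=\sum_{i<k}A^{t_k-t_i}w_i+w_k+O(1),
\]
this confines $\pi_{j(k)}w_k$ to at most $C$ level $0$ cells, which are determined by $w_1,\dots,w_{k-1}$. By independence, the mass of the ball is at most
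\[
\prod_{k:\,t_k\leq t/\chi_1}C\exp\big(-l_k(\min\{h,\Psi_{j(k)}\}-\eps_k)\big).
\]
There are $o(t)$ factors, and $\sum l_k\eps_k=o(t)$. The words with $j(k)=j$ have total length $t(1/\chi_j-1/\chi_{j+1})+o(t)$. Now use~\eqref{eq:s}.
\end{proof}

\section{Proof of Theorem~\ref{thm:irr}, the totally irreducible case}\label{sec:3}

Throughout this section $A$ is totally irreducible and $(a_k)$ is a digit process of entropy $h$.

We first remove the rotation $R$ by passing to a moving frame. Let $G$ be the closure of $\{R^k\}_{k\in\Z}$, a compact abelian Lie group. Let $(\Omega,S,\PP)$ be an ergodic joining of the digit process with the rotation by $R$ on $G$. Thus $a_k\circ S=a_{k+1}$, and there is a Haar distributed $g:\Omega\to G$ with $g\circ S=Rg$. Put
\[
y:=g^{-1}x,\qquad \cP_n:=\sigma(g,\ a_k:k\leq n)=S^{-n}\cP_0 .
\]
Then $y$ is bounded and
\begin{equation}\label{eq:frame}
D^ny=(R^ng)^{-1}z_n+y\circ S^n .
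\end{equation}
The rotation has zero entropy, so the Abramov--Rokhlin formula gives $H(a_1^n\mid\cP_0)=nh$.

For a $D$-invariant subspace $V$, define $h_n(V):=H([\pi_Vy]_n\mid\cP_0)$. By~\eqref{eq:frame}, the cell $[\pi_Vy]_n$ takes at most $C$ values given $\cP_n$, and
\begin{equation}\label{eq:shift}
H([\pi_Vy]_{n+m}\mid\cP_n)=h_m(V)+O(1).
\end{equation}
It follows that $h_n(V)\leq n\min\{h,\Psi(V)\}+C$ and
\begin{equation}\label{eq:super}
h_{n+m}(V)\geq h_n(V)+h_m(V)-C.
\end{equation}
Therefore $h(V):=\lim_n h_n(V)/n$ exists, and it is monotone in $V$. The main work is to show that it is as large as it can be.

\begin{prop}\label{prop:main}
For every $D$-invariant subspace $V$ we have $h(V)=\min\{h,\Psi(V)\}$.
\end{prop}

\subsection{Separation}
This is the only place where the arithmetic of $A$ is used.

\begin{lemma}\label{lem:sep}
For every unit eigenvector $v$ of $D$ there are $C_v,\alpha>0$ such that, for all $z\in\Z^d\setminus\{0\}$ and $\eps>0$,
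\[
\PP\big(|\langle v,g^{-1}z\rangle|<\eps|z|^{1-d}\big)\leq C_v\eps^\alpha .
\]
\end{lemma}
\begin{proof}
Choose left eigenvectors $\ell_\lambda$ of $A$, one for each eigenvalue $\lambda$, which have entries in $\Z[\lambda]$ and are Galois conjugates of each other. They form a basis, so the conjugate numbers $\ell_\lambda(z)$ are non-zero. Their product is an integer, and hence $|\ell_\lambda(z)|\geq C^{-1}|z|^{1-d}$ for each $\lambda$.

If $v\in E_j$, then there are constants $c_\lambda$, not all zero, with
\[
\langle v,g^{-1}z\rangle=\sum_{|\lambda|=e^{\chi_j}}c_\lambda\,\overline{\gamma_\lambda(g)}\,\ell_\lambda(z),
\]
where $\gamma_\lambda$ is the character of $G$ with $\gamma_\lambda(R)=\lambda/|\lambda|$. If the sum has only one term, we are done.

Otherwise, note that the characters in the sum have distinct restrictions to the identity component $G^0$. Indeed, some power $R^k$ lies in $G^0$, and the numbers $\lambda^k$ are distinct. Since $G^0$ is a torus, there is a circle subgroup on which these characters are still distinct. On each coset of this circle, the sum is a trigonometric polynomial of bounded degree, with a coefficient of modulus at least $C_v^{-1}|z|^{1-d}$.

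If a polynomial of degree at most $q$ has a coefficient of modulus at least $1$, then factorising it shows that it can have modulus less than $\eps$ on the unit circle only within distance $O_q(\eps^{1/q})$ of a root. Integrating over the cosets completes the proof.
\end{proof}

\subsection{Entropy in a window}
We prove Proposition~\ref{prop:main} by induction on $\dim V$, the case $V=\{0\}$ being trivial. Assume that it holds for all proper $D$-invariant subspaces of $V$, and suppose for a contradiction that
\begin{equation}\label{eq:contra}
h(V)<\min\{h,\Psi(V)\}.
\end{equation}
For a unit eigenvector $v\in V$ with eigenvalue $e^{\chi_v}$, let $V^v=V\cap v^\perp$. Since $h(V^v)\leq h(V)<h$, the induction hypothesis gives
\begin{equation}\label{eq:hyper}
h(V^v)=\Psi(V^v)=\Psi(V)-\chi_v .
\end{equation}

Let $\nu_\omega$ be the conditional law of $\pi_Vy$ given $\cP_0$. By~\eqref{eq:frame}, the conditional law of $D^n\pi_Vy$ given $\cP_n$ is a translate of $\nu_{S^n\omega}$. For $w\in V$, let $\eta_w$ be the uniform measure on the segment $[0,w]$. The next lemma says that smearing $\nu_\omega$ along any segment gives almost full entropy.

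\begin{lemma}\label{lem:window}
For every $\eps>0$ and all large $l$, there is a set $\cG\subseteq\Omega$ with $\PP(\cG)>1-\eps$ such that for $\omega\in\cG$,
\begin{enumerate}[(i)]
\item $H_{0,l}(\nu_\omega)\geq l(h(V)-\eps)$;
\item $H_{0,l}(\eta_w*\nu_\omega)\geq l(\Psi(V)-\eps)$ for every $w\in V$ with $|w|\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For every $b\geq1$, telescoping gives $H_{0,l}\geq\frac1b\sum_{i<l}H_{i,i+b}-Cb$. Combining this with concavity, we find that for almost every $\omega$ and all $w\in V$,
\begin{equation}\label{eq:tele}
H_{0,l}(\eta_w*\nu_\omega)\geq\frac1b\,\E\Big[\sum_{i=0}^{l-1}H_{0,b}(\eta_{D^iw}*\nu_{S^i\omega})\,\Big|\,\cP_0\Big]-\frac{Cl}b-Cb .
\end{equation}
Take $w=0$ and divide by $l$. By the mean ergodic theorem, the right hand side converges in $L^1$, as $l\to\infty$, to a constant which is at least $(h_b(V)-C)/b$. Choosing $b$ large gives (i).

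For (ii), we first check that $h_b(V^v)/b\to\Psi(V^v)$ uniformly in $v$. If $v,v'$ lie in the same eigenspace and $|v-v'|\leq e^{-n\chi_J}$, then $|h_n(V^v)-h_n(V^{v'})|\leq C$ by (E2). Together with~\eqref{eq:super}, this gives
\[
h_b(V^{v'})\geq\lfloor b/n\rfloor\,(h_n(V^v)-C)\qquad\text{for all }b.
\]
Uniformity follows from~\eqref{eq:hyper} and compactness. Hence, if $b$ is large, the function
\[
\Delta(\omega,v):=\max\big\{0,\ b\Psi(V^v)-H_b(\pi_{V^v}\nu_\omega)\big\}
\]
satisfies $\E\Delta(\cdot,v)\leq\eps b/(4J)$ for every unit eigenvector $v\in V$.

Let $\theta=e^{-b\chi_J}$, and let $\mathcal N$ be a finite $(\theta/2)$-dense set of unit eigenvectors in each eigenspace of $D|_V$. Given $w$, consider the components of $D^iw$ in the spaces $E_j$. The ratio of the norms of two non-zero components is a non-constant geometric progression in $i$. Thus, for all $i$ outside a set whose size is bounded in terms of $b$ alone, one component dominates and the direction of $D^iw$ is within $\theta$ of some $v\in\mathcal N$. For a given $w$, at most $J$ vectors $v$ are needed.

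Take such an $i$. As $|D^iw|\geq1$, the measure $\eta_{D^iw}$ is an average of translates of $\eta_{w'}$, where $w'$ is parallel to $D^iw$ and $1\leq|w'|\leq2$. By (E2), we may replace $w'$ by $|w'|v$ at a cost of $O(1)$. Applying the chain rule in a basis containing $v$, we obtain for every $\omega'$ that
\[
H_{0,b}(\eta_{D^iw}*\nu_{\omega'})\geq H_b(\pi_{V^v}\nu_{\omega'})+b\chi_v-C\geq b\Psi(V)-\Delta(\omega',v)-C .
\]
Substituting this into~\eqref{eq:tele} gives
\[
\inf_{|w|\geq1}\frac{H_{0,l}(\eta_w*\nu_\omega)}{l}\geq\Psi(V)-\frac Jb\max_{v\in\mathcal N}\E\Big[\frac1l\sum_{i=0}^{l-1}\Delta(S^i\omega,v)\,\Big|\,\cP_0\Big]-\frac Cb-\frac{O_b(1)}l .
\]
As $l\to\infty$, the right hand side converges in $L^1$ to a constant which is at least $\Psi(V)-\eps/4-C/b$. This proves (ii).
\end{proof}

\subsection{Approximate translation invariance}
We now use the surplus $h-h(V)>0$ to produce the segments. For large $n$, split $Z:=\pi_Vy$ as
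\[
Z=X+Y,\qquad X:=\pi_Vg^{-1}\sum_{k\leq n}A^{-k}a_k,\qquad Y:=\pi_Vg^{-1}\sum_{k>n}A^{-k}a_k ,
\]
where the first sum starts at $k=1$. Let $\cF_i:=\cP_0\vee\sigma([X]_i)$. These $\sigma$-algebras increase with $i$ and are contained in $\cP_n$.

Fix a unit eigenvector $v\in V$. By~\eqref{eq:frame}, $\langle v,X\rangle=e^{-n\chi_v}\langle v,(R^ng)^{-1}z_n\rangle$, and $R^ng$ is Haar distributed. Two values of $z_n$ differ by an integer vector of norm at most $Ce^{n\chi_J}$. Lemma~\ref{lem:sep} and a union bound therefore give an integer $q\geq2$ such that, outside an event in $\sigma(g)$ of probability $o(1)$, the cell $[X]_{qn}$ and $g$ determine $a_1^n$.

Put $N=qn$. Then $H([X]_N\mid\cP_0)=nh-o(n)$, whereas $H([X]_n\mid\cP_0)=h_n(V)+O(1)$. Hence
\begin{equation}\label{eq:surplus}
H([X]_N\mid\cF_n)=n(h-h(V))+o(n).
\end{equation}

On the other hand, the first $n$ digits carry little further information about either $a_{n+1}^N$ or $[Z]_N$. By stationarity and~\eqref{eq:shift},
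\begin{align}
H(a_{n+1}^N\mid\cP_0)-H(a_{n+1}^N\mid\cP_n)&\leq H(a_1^{N-n})-(N-n)h=o(n),\label{eq:mi1}\\
H([Z]_N\mid\cF_n)-H([Z]_N\mid\cP_n)&\leq h_N(V)-h_n(V)-h_{N-n}(V)+C=o(n).\label{eq:mi2}
\end{align}

Let $\kappa$ be the uniform measure on the unit cube of $V$. For a signed measure $\rho$, let $\|\rho\|_*$ be the total variation norm of $\rho*\kappa$. This seminorm is translation invariant. If two random vectors are always within distance $\theta$ of each other, then their laws are within $C\theta$ in it.

Let $\rho_i$ and $\zeta_i$ be the conditional laws of $D^iY$ and $D^iZ$ given $\cF_i$. We write $\operatorname{av}_i$ for the average over $n\leq i<N$.

\begin{lemma}\label{lem:pinsker}
As $n\to\infty$, we have $\operatorname{av}_i\E\|\rho_i*\delta_{D^iX}-\zeta_i\|_*\to0$.
\end{lemma}
\begin{proof}
Fix $m$, and let $\Xi$ be either $a_{n+1}^N$ or $[Z]_N$. Telescoping and~\eqref{eq:mi1}, \eqref{eq:mi2} give
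\[
\sum_{i=n}^{N-1}\big(H(\Xi\mid\cF_i)-H(\Xi\mid\cF_{i+m})\big)\leq m\big(H(\Xi\mid\cF_n)-H(\Xi\mid\cP_n)\big)=o(n).
\]
By Pinsker's inequality, the expected total variation distance between the conditional laws of $\Xi$ given $\cF_i$ and given $\cF_{i+m}$ tends to $0$ on average over $i$.

Let $\rho_i'$ and $\zeta_i'$ be the conditional laws of $D^iY$ and $D^iZ$ given $\cF_{i+m}$. For $i\leq N-m$, the vector $D^iY$ is within $Ce^{-m\chi_1}$ of a function of $g$ and $a_{n+1}^N$. Likewise $D^iZ$ is within $Ce^{-m\chi_1}$ of a function of $[Z]_N$. Therefore
\[
\operatorname{av}_i\E\big(\|\rho_i-\rho_i'\|_*+\|\zeta_i-\zeta_i'\|_*\big)\leq Ce^{-m\chi_1}+o(1).
\]
Finally, $\cF_{i+m}$ determines $D^iX$ to within $Ce^{-m\chi_1}$, so $\|\rho_i'*\delta_{D^iX}-\zeta_i'\|_*\leq Ce^{-m\chi_1}$. Let $n\to\infty$ and then $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:inv}
There are $c,p>0$ with the following property. For every $\tau>0$ and all large $n$, there are events $\mathcal E_i\in\cF_i$ with $\operatorname{av}_i\PP(\mathcal E_i)\geq p$, such that on $\mathcal E_i$ there exists $u\in V$ with
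\[
c\leq|u|\leq C\qquad\text{and}\qquad\|\rho_i*\delta_u-\rho_i\|_*\leq\tau .
\]
\end{lemma}
\begin{proof}
Let $c=e^{-m\chi_J}$, with $m$ to be chosen. Consider the $\cF_i$-measurable set
\[
\Gamma_i:=\big\{\xi\in D^i[X]_i:\ \|\rho_i*\delta_\xi-\zeta_i\|_*\leq\tau/2\big\},
\]
which has diameter at most $C$. Let $\mathcal E_i$ be the event that its diameter exceeds $c$. On $\mathcal E_i$ we may take for $u$ the difference of two points of $\Gamma_i$.

Outside $\mathcal E_i$, the set $D^{-i}\Gamma_i$ meets at most $C$ cells of level $i+m$. With (E1), this gives
\[
H([X]_{i+m}\mid\cF_i)\leq C+Cm\big(\PP(\mathcal E_i)+\PP(D^iX\notin\Gamma_i)\big).
\]
The last probability tends to $0$ on average, by Lemma~\ref{lem:pinsker}. By telescoping and~\eqref{eq:surplus}, the average of the left hand side is at least $m(h-h(V))/(q-1)-o(1)$. Consequently,
\[
\liminf_{n\to\infty}\operatorname{av}_i\PP(\mathcal E_i)\geq\frac{h-h(V)}{C(q-1)}-\frac1m .
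\]
The right hand side does not depend on $\tau$, and it is positive if $m$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Take $c$ and $p$ from Lemma~\ref{lem:inv}. Let $\eps>0$, and take a large $l$ and the set $\cG$ from Lemma~\ref{lem:window}. Put $k=\lceil e^{l\chi_J}/c\rceil$, and let $\tau$ be small in terms of $k$. For $n+l\leq i<N$, define
\[
\Theta_i:=H_{0,l}(D^{-l}\rho_i),\qquad \beta_i:=\PP(S^{i-l}\omega\in\cG\mid\cF_i).
\]
Since $\cF_i\subseteq\cP_{i-l}$, the measure $D^{-l}\rho_i$ is the conditional expectation, given $\cF_i$, of a translate of $\nu_{S^{i-l}\omega}$. Concavity and Lemma~\ref{lem:window}~(i) give
\begin{equation}\label{eq:theta1}
\Theta_i\geq l(h(V)-\eps)\beta_i-C .
\end{equation}

On $\mathcal E_i$ we can do better. With $u$ as in Lemma~\ref{lem:inv}, the $k$ measures $\rho_i*\kappa*\delta_{ju}$, $0\leq j<k$, are within $k\tau$ of each other in total variation. The amount by which $H_0$ of their average exceeds the average of their $H_0$ is the mutual information between a uniform index $j$ and the level $0$ cell. This is at most $1$ if $\tau$ is small enough in terms of $k$. By (E2), it follows that
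\[
H_0(\rho_i*\eta_{ku})\leq H_0(\rho_i)+C ,
\]
where $C$ does not depend on $k$ or $l$.

The vector $w=kD^{-l}u$ has $|w|\geq1$. By (E3), the last inequality says that convolving $D^{-l}\rho_i$ with $\eta_w$ raises $H_l$ by at most $C$. By (E4), it lowers $H_0$ by at most $C$. Using concavity and Lemma~\ref{lem:window}~(ii), we obtain
\begin{equation}\label{eq:theta2}
\Theta_i\geq H_{0,l}(D^{-l}\rho_i*\eta_w)-C\geq l(\Psi(V)-\eps)\beta_i-C\qquad\text{on }\mathcal E_i .
\end{equation}
As $\E\beta_i>1-\eps$, the bounds~\eqref{eq:theta1} and~\eqref{eq:theta2} yield
\begin{equation}\label{eq:theta3}
\E\Theta_i\geq l\big(h(V)+(\Psi(V)-h(V))\PP(\mathcal E_i)-C\eps\big)-C .
\end{equation}

In the other direction, $\E\Theta_i\leq H([Y]_i\mid[Y]_{i-l},\cP_0)+C$, and so
\[
\sum_{i=n+l}^{N-1}\E\Theta_i\leq l\,H([Y]_N\mid\cP_0)+C(N-n).
\]
The cell $[Y]_N$ takes at most $C$ values given $g$ and $a_{n+1}^N$. Hence~\eqref{eq:mi1} implies that
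\[
H([Y]_N\mid\cP_0)\leq H([Y]_N\mid\cP_n)+o(n)=(N-n)h(V)+o(n).
\]
Compare this with~\eqref{eq:theta3}, divide by $l(N-n)$ and let $n\to\infty$. The result is
\[
(\Psi(V)-h(V))\,p\leq C\eps+C/l .
\]
Since $p$ does not depend on $\eps$ or $l$, this contradicts~\eqref{eq:contra}.
\end{proof}

\subsection{From entropy to dimension}
We use the theorem of D.-J. Feng~\cite{Feng} that the projection of an ergodic shift-invariant measure by a contracting affine iterated function system is exact dimensional. The dimension of such a measure equals its entropy dimension~\cite{Young}.

\begin{proof}[Proof of Theorem~\ref{thm:irr}]
Lift $\mu$ to a digit process of entropy $h\geq h(\mu)$. We estimate the entropy of the approximate cube~\eqref{eq:cube} of $y$ by the chain rule, revealing its entries in the order $j=J,\dots,1$. The entries with index greater than $j$ take at most $C$ values given $\cP_{n_{j+1}}$. So by~\eqref{eq:shift} and Proposition~\ref{prop:main},
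\[
H\big([\pi_1y]_{n_1},\dots,[\pi_Jy]_{n_J}\mid\cP_0\big)\geq\sum_{j=1}^Jh_{n_j-n_{j+1}}(V_j)-C=t\,s_A(h)+o(t).
\]
As $x=gy$ and $g$ is a $\cP_0$-measurable isometry, the entropy of $x$ at scale $e^{-t}$ is also at least $t\,s_A(h)+o(t)$. Hence the law of $x$ is exact dimensional with dimension at least $s_A(h)$. The projection to $\T^d$ is a local isometry, so every set of positive $\mu$-measure has Hausdorff dimension at least $\dH\mu\geq s_A(h(\mu))$.

Conversely, by the Brin--Katok formula~\cite{BrinKatok} and Egorov's theorem, some set of positive measure is covered by $e^{nh(\mu)+o(n)}$ Bowen balls of order $n$. Lemma~\ref{lem:cover} gives $\dH\mu\leq s_A(h(\mu))$.

Finally, $T$ is positively expansive, so an invariant set $K$ carries an ergodic measure $\mu$ of maximal entropy. Then
\[
s_A(h_{\mathrm{top}}(K))=\dH\mu\leq\dH K\leq\underline{\dim}_{\mathrm B}K\leq\dU K\leq s_A(h_{\mathrm{top}}(K)).\qedhere
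\]
\end{proof}

\section{Proof of Theorem~\ref{thm:gap}, the dimension gap}\label{sec:4}

Let $\cA_1,\cA_2$ be non-empty sets of digits. A word \emph{follows} a pattern $i_1\ldots i_n\in\{1,2\}^n$ if its $k$th digit belongs to $\cA_{i_k}$ for every $k$. We first show that long runs of the two sets behave like a single set with the average entropy.

\begin{lemma}\label{lem:good}
Let $A$ be totally irreducible, let $\cA_1,\cA_2\subseteq\cA$ be non-empty, and put $h=\frac12\log(\#\cA_1\cdot\#\cA_2)$. For every $P\geq1$ and all large $r$, there is a random word of length $n=2Pr$ following $(1^P2^P)^r$ whose value $w$ satisfies
\[
\PP(\pi_jw\in Q)\leq\exp\big(-n(\min\{h,\Psi_j\}-1/P)\big)
\]
for all $j$ and all level $0$ cells $Q$ of $V_j$.
\end{lemma}
\begin{proof}
Write $h_j=\min\{h,\Psi_j\}$. Let $z$ be the value of a word chosen uniformly from the $e^{nh}$ words that follow the pattern. This word consists of $r$ consecutive terms of an i.i.d.\ digit process for the totally irreducible matrix $A^{2P}$. Since $A^nx=z+O(1)$, Proposition~\ref{prop:main} and (E2), (E3) show that
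\[
H([\pi_jz]_0)\geq nh_j-o(n)\qquad\text{as }r\to\infty .
\]

Let $I_j(z)$ be minus the logarithm of the probability of the cell $[\pi_jz]_0$, so that $\E I_j=H([\pi_jz]_0)$. We always have $I_j\leq nh$. Moreover, at most $Ce^{n\Psi_j}$ cells occur, so $\PP(I_j>n\Psi_j+t)\leq Ce^{-t}$. Therefore $\E\max\{0,I_j-nh_j\}\leq C$, and hence $\E|I_j-nh_j|=o(n)$. It follows that for large $r$ the set
\[
\mathrm{Good}:=\big\{z:\ I_j(z)\geq n\big(h_j-\tfrac1{2P}\big)\text{ for every }j\big\}
\]
has probability at least $1/2$. Let $w$ be uniform on $\mathrm{Good}$. Then $\PP(\pi_jw\in Q)\leq2e^{-n(h_j-1/(2P))}$, which is enough for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We construct the set for a power $A^k$, and return to $A$ at the end. Passing to a power does not change $\chi/\chi'$. So we may assume that the characteristic polynomial of $A$ is reducible, and that no ratio of two distinct eigenvalues is a root of unity.

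\smallskip
\emph{Step 1: two irreducible pieces.}
Let $U_0$ be a minimal non-zero rational invariant subspace whose eigenvalues are the conjugates of $\lambda$. By reducibility, $U_0\neq\R^d$. Let $U\supsetneq U_0$ be a rational invariant subspace that is minimal with this property. The maps $B$ and $B'$ induced by $A$ on $U_0$ and $U/U_0$ are both totally irreducible.

Let $U_1\subseteq U$ be the sum of the generalised eigenspaces of $A|_U$ belonging to the eigenvalues of $B'$. It is rational and invariant, and it maps onto $U/U_0$. We regard $B$ as an integer matrix on the lattice $\Z^d\cap U_0$, and $B'$ as an integer matrix on the image of $\Z^d\cap U_1$ in $U/U_0$.

The two smallest exponents of $B$ are $\chi<\chi'$. Let $m$ be the multiplicity of $\chi$ for $B$. Let $\chi''$ be the smallest exponent of $B'$, which is also the smallest exponent of $A|_{U_1}$.

\smallskip
\emph{Step 2: two phases.}
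Write $\vartheta=\chi/\chi'$ and put
\[
h_1=(m+\tfrac12)\chi,\qquad h_1'=0,\qquad h_2=(m-\tfrac12)\chi,\qquad h_2'=\tfrac12(1+\vartheta)\chi''.
\]
Then $h_i\leq\log|\det B|$ and $h_i'\leq\chi''\leq\log|\det B'|$. By~\eqref{eq:s2},
\begin{equation}\label{eq:values}
\begin{gathered}
s_B(h_i)+\frac{h_i'}{\chi''}=m+\frac\vartheta2\quad(i=1,2),\\
s_B\Big(\frac{h_1+h_2}2\Big)+s_{B'}\Big(\frac{h_1'+h_2'}2\Big)=m+\frac{1+\vartheta}4 .
\end{gathered}
\end{equation}
Choose sets $\cA_i$ of $\lfloor e^{h_i}\rfloor$ digits for $B$, and sets $\cA_i'$ of $\lfloor e^{h_i'}\rfloor$ digits for $B'$. Replacing $A$ by a high power multiplies all exponents by the same large factor. We may therefore assume that rounding changes the quantities in~\eqref{eq:values} by less than $\eps/2$. Lift each digit of $B'$ to a vector in $\Z^d\cap U_1$, keeping the same notation.

For $\ii=i_1i_2\ldots\in\{1,2\}^{\mathbb N}$, define
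\[
F(\ii):=\Big\{\sum_{k\geq1}A^{-k}(a_k+a_k'):\ a_k\in\cA_{i_k},\ a_k'\in\cA'_{i_k}\Big\}.
\]
For a constant sequence, $F(i^\infty)$ is the sum of a subset of $U_0$ and a subset of $U_1$. Apply Lemma~\ref{lem:cover} to $B$ and to $A|_{U_1}$. Since the upper box dimension is subadditive under sums of sets, we get
\begin{equation}\label{eq:pure}
\dU F(i^\infty)\leq m+\frac\vartheta2+\frac\eps2\qquad(i=1,2).
\end{equation}

\smallskip
\emph{Step 3: switching.}
For each $P\geq1$, choose $r_P$ so large that Lemma~\ref{lem:good} applies to both $B$ and $B'$, and let $n_P=2Pr_P$. Form a sequence $\ii^*$ by writing the pattern $(1^P2^P)^{r_P}$ a total of $n_{P+1}$ times, for $P=1,2,\ldots$ in turn. A pattern of length $n_P$ is preceded by at least $n_{P-1}n_P$ symbols, so the lengths of the patterns satisfy the assumptions of Proposition~\ref{prop:blocks}.

Fill each pattern independently with the random words of Lemma~\ref{lem:good}, and do so independently for $B$ and $B'$. This gives independent random points $\xi\in U_0$ and $\xi'\in U_1$ with $\xi+\xi'\in F(\ii^*)$.

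Suppose that $\xi+\xi'$ lies in a given ball of radius $r$. Then the image of $\xi'$ in $U/U_0$ lies in a given ball of radius $O(r)$. Conditionally on $\xi'$, the point $\xi$ lies in a given ball of radius $r$. We apply Proposition~\ref{prop:blocks} to both events and multiply the bounds. The mass distribution principle and~\eqref{eq:values} then give
\begin{equation}\label{eq:mixed}
\dH F(\ii^*)\geq m+\frac{1+\vartheta}4-\frac\eps2 .
\end{equation}

\smallskip
\emph{Step 4: the invariant set.}
A \emph{change} in a word is a pair of adjacent, different symbols. Let $\phi(n)$ be the largest number of changes in a subword of $\ii^*$ of length $n$. The function $\phi$ is non-decreasing and unbounded, and $\phi(2)=1$. Since the runs of $\ii^*$ have lengths tending to infinity, $\phi(n)=o(n)$.

Let $\Upsilon$ be the set of sequences in which, for every $n$, each subword of length $n$ has at most $\phi(n)$ changes. This is a subshift containing $\ii^*$, and the shift maps it onto itself. It is transitive. Indeed, two admissible words can be joined by $L$ copies of the last symbol of the first followed by $L$ copies of the first symbol of the second, once $\phi(L)$ exceeds the sum of their lengths.

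The sequences $(i_k,a_k,a_k')_{k\geq1}$ with $\ii\in\Upsilon$, $a_k\in\cA_{i_k}$ and $a'_k\in\cA'_{i_k}$ therefore form a transitive subshift $\Sigma$. It factors onto
\[
K:=\bigcup_{\ii\in\Upsilon}F(\ii)\bmod\Z^d ,
\]
so $K$ is compact and transitive, and $TK=K$.

Every invariant measure on $K$ lifts to an invariant measure on $\Sigma$. The lift gives the event $\{i_1\neq i_2\}$ mass at most $\phi(n)/(n-1)$ for every $n\geq2$, hence mass zero. Thus every invariant measure on $K$ is carried by $F(1^\infty)\cup F(2^\infty)\bmod\Z^d$. By~\eqref{eq:pure} and~\eqref{eq:mixed},
\[
\dH K-\dD K\geq\frac{1-\vartheta}4-\eps .
\]

Finally, let $T$ again denote the original map, so that $K$ was built for some $T^k$. The set $K'=K\cup TK\cup\dots\cup T^{k-1}K$ is transitive for $T$, and $TK'=K'$. Moreover $(K',T^k)$ is a factor of a disjoint union of $k$ copies of $\Sigma$. Hence every invariant measure on $K'$ is carried by finitely many linear images of $F(1^\infty)$ and $F(2^\infty)$, and the same estimate holds for $K'$.
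\end{proof}

\section{Proof of Theorem~\ref{thm:class}, the classification}\label{sec:5}

It remains to treat balanced matrices, for which we quote the weighted variational principle of Feng and Huang~\cite{FengHuang}. Let $K=K_J\to\dots\to K_1$ be a chain of factor maps between compact metric dynamical systems, and let $\tau_j:K\to K_j$ be the compositions. Define the weighted Bowen ball
\[
B_n(x,\eps):=\big\{y\in K:\ \operatorname{dist}(T^i\tau_jx,T^i\tau_jy)<\eps\text{ for all }j\text{ and }0\leq i<\lceil n/\chi_j\rceil\big\}.
\]
The weighted entropy $h^{\mathrm w}(K)$ is defined in the same way as Hausdorff dimension, using covers by such balls with $B_n(x,\eps)$ costing $e^{-sn}$, and then letting $\eps\to0$. They prove that
\[
h^{\mathrm w}(K)=\sup_\mu h^{\mathrm w}(\mu),\qquad\text{where }h^{\mathrm w}(\mu):=\sum_{j=1}^J\Big(\frac1{\chi_j}-\frac1{\chi_{j+1}}\Big)h(\tau_j\mu).
\]
They also prove that if $\mu$ is ergodic, then $\lim_{\eps\to0}\liminf_{n}-\frac1n\log\mu(B_n(x,\eps))=h^{\mathrm w}(\mu)$ for $\mu$-almost every $x$.

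\begin{proof}[Proof of Theorem~\ref{thm:class}]
Clearly (i) implies (ii), and (ii) implies (iii) by Theorem~\ref{thm:gap}. If $A$ is totally irreducible, then (i) follows from Theorem~\ref{thm:irr}.

Let $A$ be balanced. Then each $E_j$ is rational. Let $\tau_j$ be the quotient map of $\T^d$ by the subtorus tangent to $E_{j+1}\oplus\dots\oplus E_J$, and put $K_j=\tau_jK$. The singular values of $A^i|_{E_j}$ equal $e^{i\chi_j}$ up to factors polynomial in $i$. Hence, for small fixed $\eps$ and large $n$, the set $B_n(x,\eps)$ lies between the balls in $K$ with centre $x$ and radii $n^{-C}e^{-n}$ and $n^Ce^{-n}$.

It follows that $\dH K=h^{\mathrm w}(K)$, and that $\dH\mu=h^{\mathrm w}(\mu)$ for ergodic $\mu$. All the quotient maps are expanding, so $\mu\mapsto h^{\mathrm w}(\mu)$ is upper semicontinuous and affine. It therefore attains its maximum at an ergodic measure, and this measure has full dimension.
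\end{proof}

\section{Consequences and questions}\label{sec:6}

Theorem~\ref{thm:irr} applies to self-affine sets with integer data, without any separation condition.

\begin{prop}
Let $A$ be expanding and totally irreducible, and let $\mathcal D\subset\Z^d$ be finite and non-empty. Let $F$ be the non-empty compact set with $AF=F+\mathcal D$. Then
\[
\dH F=\dB F=s_A(h),\qquad\text{where }h=\lim_{n\to\infty}\frac1n\log\#\big(\mathcal D+A\mathcal D+\dots+A^{n-1}\mathcal D\big).
\]
Moreover, $\dH\partial F=\dB\partial F$.
\end{prop}
\begin{proof}
Since $AF=F+\mathcal D$ and $A(\partial F)\subseteq\partial F+\mathcal D$, both $F$ and $\partial F$ project to invariant sets. The set $F$ is the union of the sets $A^{-n}(z+F)$ over $z\in\mathcal D+\dots+A^{n-1}\mathcal D$. Each of them is covered by boundedly many Bowen balls of order $n$ and fixed small radius, and each such ball meets boundedly many of them. So the projection of $F$ has entropy $h$, and Theorem~\ref{thm:irr} applies.
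\end{proof}

In particular, the boundary of an integral self-affine tile with a totally irreducible matrix has equal Hausdorff and box dimensions.

\subsection*{Questions}
For matrices that are neither totally irreducible nor balanced, we do not obtain a formula for $\dH K$. By Theorem~\ref{thm:gap}, such a formula cannot be a supremum of dimensions of invariant measures. We have also made no attempt to optimise the gap. How large can it be for a given matrix?

The sets in Theorem~\ref{thm:gap} are transitive, but they allow changes of phase only with frequency zero. Specification would allow the phases to alternate periodically, so our argument says nothing in that setting. Does every sofic invariant set of an expanding toral endomorphism carry a measure of full dimension? Can a minimal set have a gap?

Finally, Theorem~\ref{thm:irr} shows that for a totally irreducible matrix the intermediate dimensions of an invariant set do not depend on the interpolation parameter. It would be interesting to find them for the sets of Section~\ref{sec:4}, where the windows of~\cite{Kolossvary,BK} interact with the surplus entropy passed from one phase to the next.

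\end{document}
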